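\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem*{theoremAp}{Theorem A$'$}
\newtheorem*{theoremBp}{Theorem B$'$}
\newtheorem*{theoremCp}{Theorem C$'$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\G}{\Gamma}
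\newcommand{\e}{\varepsilon}
\newcommand{\db}{\bar\partial_b}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\pr}{pr}

\title[analytic rigidity of unipotent foliations]{analytic rigidity of unipotent foliations and actions on quotients of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study perturbations of the action of a maximal unipotent subgroup on a compact quotient of a linear simple Lie group of real rank at least three. First, we show that every nearby real-analytic foliation is analytically conjugate to a homogeneous foliation. Second, we show that every nearby real-analytic action is analytically conjugate to a homogeneous action. Both results also hold for many horospherical subgroups. Closeness is measured on a fixed, arbitrarily thin, complex neighborhood, and the first result is false in general for the $C^\infty$ topology. These build on the cocycle rigidity theorem of F.~Ram\'irez.
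\end{abstract}

\maketitle

\section{Introduction}

Our subject is the local rigidity of unipotent actions on compact quotients $G/\G$ of simple Lie groups. The aim is to show that, in higher rank, one cannot leave the homogeneous category by a small analytic perturbation. This holds even when the perturbation is only a foliation and no group is assumed to act along its leaves.

In \cite{KS1}, Katok and Spatzier proved cocycle rigidity for the standard higher-rank Anosov actions. In \cite{KS2} they proved the nonlinear counterpart, the local rigidity of these actions and of their orbit foliations. That proof starts from the structural stability supplied by hyperbolicity, for which unipotent actions have no substitute.

In \cite{R}, Ram\'irez carried out the linear step for unipotent actions, building on Flaminio--Forni \cite{FF} and Mieczkowski \cite{Mi}. He showed that smooth real cocycles over the action of a maximal unipotent subgroup $N$ are cohomologous to constants when $G$ contains two commuting copies of $\SL(2,\RR)$. By a theorem of Maruhashi \cite{Ma}, this classifies the perturbations that keep the orbits of $N$.

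For perturbations that move the orbits, Damjanovi\'c and Katok \cite{DK1,DK2} proposed a KAM scheme. The strongest results of this kind that we know for semisimple quotients are those of Z.~J.~Wang \cite{W}. She proved $C^\infty$ local rigidity for a large class of \emph{abelian} unipotent actions that are stable under algebraic perturbations, including the abelian subgroups of maximal dimension in $\SL(m,\RR)$, $m\ge 6$. For certain unstable abelian actions she proved transversal rigidity, which concerns parametrized families rather than individual perturbations. We know of no earlier local rigidity theorem for the orbit foliation of a unipotent group on these spaces, nor for the action of $N$.

In the next two statements, ``close'' means uniformly close on a complex neighborhood of $G/\G$, which is arbitrary but fixed in advance. We prove the following.

\begin{theoremAp}
Let $G$ be a connected linear simple Lie group of real rank at least $3$, let $\G\subset G$ be a cocompact lattice, and let $N\subset G$ be a maximal unipotent subgroup. Then every real-analytic foliation of $G/\G$ that is sufficiently close to the foliation by $N$-orbits is analytically conjugate to the orbit foliation of a connected Lie subgroup of $G$.
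\end{theoremAp}

\begin{theoremBp}
With $G$, $\G$ and $N$ as above, every real-analytic action of $N$ on $G/\G$ that is sufficiently close to the standard one is analytically conjugate to the action defined by a homomorphism $N\to G$.
\end{theoremBp}

There is no Diophantine, transversality or stability hypothesis, and no invariant measure is assumed. The subgroups that occur in Theorem A$'$ can be very different from $N$. Some contain partially hyperbolic elements, and when $G$ is split some are compact. The compact ones show that the topology on the space of foliations matters.

\begin{theoremCp}
For $G=\Sp(2r,\RR)$, $r\geq 3$, and $\G$ torsion-free, Theorem A$'$ becomes false if closeness is measured in the $C^\infty$ topology.
\end{theoremCp}

The reason behind Theorems A$'$ and B$'$ is a Hartogs phenomenon. A thin complex tube around $G/\G$ is pseudoconvex, but we show that, relative to the complexified unipotent orbits, its boundary has at least two concave directions. The cohomology equation on that boundary is therefore subelliptic, and this persists under perturbation.

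That concavity gives finiteness of cohomology is the classical idea of Andreotti--Grauert \cite{AG} and Kohn (see \cite{FK}). Complex tubes have been used for Anosov flows by Guedes Bonthonneau and J\'ez\'equel \cite{GJ}. The main new step here is the concavity itself, Proposition \ref{levi}.

More general and more precise forms of the three theorems appear in Section \ref{results}. We do not treat real rank at most two, or nonuniform lattices.

\section{Background, Definitions, and Statement of Results}

\subsection{Tubes}
Throughout, $G$ is a connected noncompact simple Lie group contained in its complexification $G_\CC$, the lattice $\G\subset G$ is cocompact, $M=G/\G$, and $n=\dim G$. Let $B$ be the Killing form and $\g=\kk\oplus\p$ a Cartan decomposition with involution $\theta$. Put $X^*=-\theta X$ and $\ip{X}{Y}=B(X,Y^*)$, so that $\ad X^*$ is the adjoint of $\ad X$. We extend $B$ bilinearly, and $\ip{\cdot}{\cdot}$ as a Hermitian product, to $\g_\CC$.

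We regard $X\in\g$ as the vector field $(X\psi)(x)=\frac{d}{dt}\psi(\exp(-tX)x)|_{t=0}$. This respects brackets and trivializes $TM$. For small $\rho>0$ let
\[
\Omega_\rho=\{\exp(iw)x:\ w\in\g,\ |w|<\rho,\ x\in M\}\subset G_\CC/\G,\qquad \Sigma_\rho=\partial\Omega_\rho .
\]
The pairs $(w,x)$ are coordinates near $M$, and $\varphi=|w|^2/2$ is strictly plurisubharmonic there. Fix $\rho_*>0$ so that both statements hold on $\Omega_{3\rho_*}$; we shrink $\rho_*$ once more in Proposition \ref{levi}. For $\rho\le2\rho_*$ the tube $\Omega_\rho$ is Stein, with strictly pseudoconvex boundary.

For a holomorphic $\psi$ write $|\psi|_\rho=\sup_{\Omega_\rho}|\psi|$, and call $\psi$ \emph{real} if it is real on $M$. A function has \emph{mean zero} if $\int_M\psi(w,x)\,dx=0$ for each $w$. If $\psi$ is holomorphic, then $g\mapsto\int_M\psi(gx)\,dx$ is holomorphic and constant on $G$, so it suffices to check this at $w=0$.

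\subsection{Theorems used in the proofs}
By Moore's theorem \cite{Mo}, any subgroup of $G$ with noncompact closure acts ergodically on $M$. The only other dynamical input is the following \cite[Theorem B$'$]{R}.

\begin{theorem}[Ram\'irez]\label{ram}
Let $U_1,U_2$ be nonzero nilpotent elements of the two factors of a subalgebra $\mathfrak{sl}(2,\RR)\oplus\mathfrak{sl}(2,\RR)\subset\g$. If $\psi_1,\psi_2\in C^\infty(M)$ have mean zero and $U_1\psi_2=U_2\psi_1$, then there is $P\in C^\infty(M)$ with $U_1P=\psi_1$ and $U_2P=\psi_2$.
\end{theorem}

In \cite{R} the subalgebra is assumed to come from an embedded product of groups. The proof uses only the subalgebra and the unitary representation of that product on $L^2(M)$, so a finite kernel makes no difference.

Let $\Sigma$ be a manifold and $\V\subset\CC T\Sigma$ a subbundle. A nonzero real covector $\eta$ is \emph{characteristic} if it annihilates $\V$. The \emph{Levi form} at such an $\eta$ is the Hermitian form $L\mapsto i\eta([L,\bar L])$ on the fiber of $\V$. We write $\|\cdot\|_s$ for Sobolev norms. We need three standard results, from \cite{KN}, \cite{KR} and \cite{BCT} respectively; for the first two see also \cite{FK}.

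\begin{theorem}[Kohn--Nirenberg]\label{kn}
Let $A$ be a first-order differential operator between Hermitian bundles over a closed manifold, and suppose $\|\alpha\|_{1/2}\le C(\|A\alpha\|_0+\|\alpha\|_0)$ for smooth $\alpha$. Then $A^*A$ is hypoelliptic, $\ker A$ is finite-dimensional, and $C^\infty=\ker A\oplus A^*A(C^\infty)$.
\end{theorem}

\begin{theorem}[Kohn--Rossi]\label{kr}
Let $\Omega$ be a relatively compact domain in a Stein manifold of dimension at least $3$, with smooth connected strictly pseudoconvex boundary $\Sigma$. Then every smooth CR function on $\Sigma$ extends holomorphically to $\Omega$, smoothly up to the boundary, and every smooth $\db$-closed $(0,1)$-form on $\Sigma$ is $\db$ of a smooth function.
\end{theorem}

\begin{theorem}[Baouendi--Chang--Treves]\label{bct}
Suppose $\V$ has corank $l$ and annihilates smooth functions $z_1,\dots,z_l$ with independent differentials near $x\in\Sigma$. Suppose the Levi form has a negative eigenvalue at every characteristic covector over $x$. Then every smooth function annihilated by $\V$ near $x$ is, near $x$, a holomorphic function of $z_1,\dots,z_l$.
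\end{theorem}

\subsection{Main results}\label{results}
Let $\g=\g_{-k}\oplus\dots\oplus\g_k$, with $k\ge1$ and $\g_k\neq0$, be the grading by the eigenvalues of $\ad E$ for some $E\in\p$. Then $\g_j^*=\g_{-j}$. Put
\[
\uu=\bigoplus_{j>0}\g_j,\qquad \q=\g_0\oplus\uu,\qquad V=\g_k,\qquad \p_0=\p\cap\g_0 .
\]
We call the grading \emph{admissible} if the following hold.
\begin{itemize}
\item[(a)] $\dim[X,\uu]\ge2$ and $\dim[X,V]\ne1$ for all nonzero $X\in\g_0$.
\item[(b)] $\dim[X^*,V]\ge3$ for all nonzero $X\in\g_j$, $0<j<k$.
\item[(c)] $\dim[\p_0,X]\ge3$ for all nonzero $X\in V$.
\item[(d)] $V$ contains a pair $U_1,U_2$ as in Theorem \ref{ram}.
\end{itemize}
We show in Section \ref{maximal} that every $\g$ of real rank at least $3$ has an admissible grading.

In Theorems \ref{fol} and \ref{act} we fix an admissible grading, a subalgebra $\h$ with $\uu\subset\h\subset\q$, and radii $0<\rho'<\rho\le\rho_*$. Let $\h^\perp$ be the orthogonal complement of $\h$ for $\ip{\cdot}{\cdot}$.

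\begin{result}\label{fol}
There is $\e_0>0$ with the following property. Let $\beta:M\to\mathrm{Hom}(\h,\h^\perp)$ extend holomorphically to $\Omega_\rho$ with $|\beta|_\rho<\e_0$, and suppose the plane field $\{U+\beta(x)U:U\in\h\}$ is integrable. Then there are a subalgebra $\h'\subset\g$ and an analytic diffeomorphism $F$ of $M$ that carries the plane field $\h'$ to this one. Moreover $F$ extends holomorphically to $\Omega_{\rho'}$, and the distances from $F$ to the identity on $\Omega_{\rho'}$ and from $\h'$ to $\h$ are $O(|\beta|_\rho)$.
\end{result}

\begin{result}\label{act}
There is $\e_0>0$ with the following property. Let $\beta:M\to\mathrm{Hom}(\h,\g)$ extend holomorphically to $\Omega_\rho$ with $|\beta|_\rho<\e_0$, and suppose $U\mapsto U+\beta U$ is a homomorphism into the vector fields on $M$. Then an analytic diffeomorphism $F$ conjugates it to a homomorphism $\h\to\g$. The estimates of Theorem \ref{fol} hold for $F$ and for the distance from this homomorphism to the inclusion.
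\end{result}

\begin{result}\label{smooth}
Let $G=\Sp(2r,\RR)$, $r\ge3$, and let $\G$ be torsion-free. The foliation by $N$-orbits is a $C^\infty$ limit of real-analytic foliations, none of which is homeomorphic to the orbit foliation of a connected Lie subgroup of $G$.
\end{result}

Question $(Q_3)$ of \cite{W}, on abelian subgroups of maximal dimension in $\SL(m,\RR)$, is left open there for $m=4,5$. Theorem \ref{act} answers its analytic version for all $m\geq4$.

\begin{corollary}
Let $G=\SL(p+q,\RR)$ with $2\le p\le q\le p+1$, and let $H\cong\RR^{pq}$ be the unipotent group given by the upper right $p\times q$ block. Every analytic action of $H$ on $M$ that is close to the standard one, in the sense of Theorem \ref{act}, is analytically conjugate to it up to an automorphism of $H$.
\end{corollary}

\begin{proof}
The block grading is admissible by Proposition \ref{exist}. Theorem \ref{act} gives an injective homomorphism $\h\to\g$ near the inclusion. By Schur's theorem on commutative matrix algebras of maximal dimension \cite{J}, its image is $\{X:\operatorname{im}X\subset L\subset\ker X\}$ for a subspace $L$. This $L$ is both the sum of the images and the common kernel, so $\dim L=p$ by semicontinuity. Hence the image is conjugate to $\h$ in $G$.
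\end{proof}

\section{Proof of Theorems \ref{fol} and \ref{act}}

\subsection{Strategy}
We write a perturbation as a constant $c$ plus a term of mean zero, and remove the second term by Newton's method. The constant does not tend to zero during the iteration. So we need estimates for the linearized equation that are uniform in $c$, although the dynamics described by $c$ is unknown.

To get them, we combine the linearized equation with the Cauchy--Riemann equations and restrict to $\Sigma_\rho$. A Levi form computation at $c=0$ shows that the resulting system is subelliptic, and Theorem \ref{ram} then implies that it has no obstructions. Both properties pass to small $c$.

\subsection{Restatement of the problem}
Let $W=\h^\perp$ for Theorem \ref{fol} and $W=\g$ for Theorem \ref{act}. For $\beta:M\to\mathrm{Hom}(\h,W)$ put $\Phi_\beta U=U+\beta U$, and define the $W$-valued curvature
\[
R(\beta)(U,U')=[\Phi_\beta U,\Phi_\beta U']-
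\begin{cases}
\Phi_\beta\pr_\h[\Phi_\beta U,\Phi_\beta U'] &\text{for Theorem \ref{fol}},\\
\Phi_\beta[U,U'] &\text{for Theorem \ref{act}}.
\end{cases}
\]
For $F$ near the identity define $F^*\beta$ by $\Phi_{F^*\beta}=F^*\Phi_\beta\circ(\pr_\h F^*\Phi_\beta)^{-1}$ in the first case and by $\Phi_{F^*\beta}=F^*\Phi_\beta$ in the second. In both theorems the hypothesis is $R(\beta)=0$, and we seek $F$ with $F^*\beta$ constant.

For $v:M\to W$ let $F_v(x)=\exp(-v(x))x$. For a small constant $c\in\mathrm{Hom}(\h,W)$ put $U_c=U+cU$ and
\[
d^0_cv=-\tfrac{d}{dt}F_{tv}^*c\,\big|_{t=0},\qquad d^1_c\omega=\tfrac{d}{dt}R(c+t\omega)\big|_{t=0}.
\]
These operators have constant coefficients, which depend smoothly on $c$. Up to terms of order zero,
\[
d^0_cv(U)=U_cv,\qquad d^1_c\omega(U,U')=U_c\,\omega(U')-U'_c\,\omega(U).
\]
At $c=0$ they are the Lie algebra cohomology differentials of $\h$ with coefficients in $C^\infty(M)\otimes W$, where $W$ is the module $\g/\h$ or $\g$.

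Since $R$ is a tensor, $R(F_v^*c)$ is the image of $R(c)$ under a linear map depending only on $v$ and its first derivatives. Differentiating in $v$, we find that
\begin{equation}\label{dd}
d^1_cd^0_c\ \text{ has order at most one and coefficients }O(|R(c)|).
\end{equation}
All these formulas extend holomorphically to tubes. The value of $F_v^*\beta$ at $z$ is a holomorphic function of $\beta(F_vz)$, $v(z)$ and $\nabla v(z)$. Hence Taylor's formula gives, for small arguments,
\begin{align}
R(c+\omega)&=R(c)+d^1_c\omega+O(|\omega|^2+|\omega||\nabla\omega|),\label{quad1}\\
F_v^*(c+\omega)&=c+\omega-d^0_cv+O(s^2).\label{quad2}
\end{align}
In \eqref{quad2}, $s$ is a bound for $|v|$ and $|\nabla v|$ at $z$, and for $|\omega|$ and $|\nabla\omega|$ along the path $F_{tv}z$, $0\le t\le1$.

\subsection{A system on the boundary of the tube}
Let $d_c$ act on smooth forms on the tube through the holomorphic $(1,0)$ extensions of the vector fields $U_c$. It then commutes with $\bar\partial$. Put $\mathbf D_c=\bar\partial+(-1)^pd_c$ on $(0,p)$-forms with values in cochains, in total degrees $0$ and $1$. Its symbol at a covector $\eta$ is exterior multiplication by $\sigma(\eta)$, the restriction of $\eta$ to $T^{0,1}\oplus\{U_c:U\in\h_\CC\}$. Also $\mathbf D_c\mathbf D_c=d^1_cd^0_c$.

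Away from $M$ choose a $(0,1)$ vector field $\nu$ with $\nu\varphi=1$, whose coefficients in a right-invariant frame depend only on $w$. Consider cochains $\alpha$ over $\Sigma_\rho$ with $\iota_\nu\alpha=0$. They are identified with sections of $\Lambda^\bullet\V^*\otimes W$, where
\[
\V=\big(T^{0,1}\oplus\{U_c:U\in\h_\CC\}\big)\cap\CC T\Sigma_\rho .
\]
Take any extension $\tilde\alpha$ of $\alpha$ and set
\[
D_c\alpha=\iota_\nu\big(\sigma(d\varphi)\wedge\mathbf D_c\tilde\alpha\big)\big|_{\Sigma_\rho}.
\]
Another extension changes $\mathbf D_c\tilde\alpha$ by a multiple of $\sigma(d\varphi)$, so $D_c$ is well defined. Its symbol is exterior multiplication by $\eta|_\V$. Restricting forms to $T^{0,1}\Sigma_\rho$ turns $D_c$ into $\db$, and on boundary values of holomorphic cochains $D_c=d_c$.

Extend a function $v$ so that $\nu\tilde v=0$ on $\Sigma_\rho$. Then $\mathbf D_c\tilde v$ extends $D_cv$, and all first derivatives of $\tilde v$ on $\Sigma_\rho$ are combinations of tangential ones. So \eqref{dd} gives
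\begin{equation}\label{DD}
\|D_cD_cv\|_0\le C|R(c)|\,\|v\|_1 .
\end{equation}
In particular $D_0$ is a complex.

We identify $\Sigma_\rho$ with the product of the unit sphere of $\g$ and $M$. We use the product measure and right-invariant metrics on the bundles. The coefficients of $D_c$ and $D_c^*$ are then smooth in $(c,\rho)$ and independent of $x\in M$. Thus these operators, and likewise $\db$, commute with averaging over $M$.

For $c=0$ the construction makes sense for any finite-dimensional $\h$-module $W$. We will also use it with $\h=\uu$ and the trivial module.

\subsection{The Levi form}

\begin{proposition}\label{levi}
If $\rho_*$ is small enough, $0<\rho\le\rho_*$ and $c=0$, then the Levi form of $\V$ has at least two positive and two negative eigenvalues at every characteristic covector.
\end{proposition}

The difficult case of the proof rests on an algebraic lemma.

\begin{lemma}\label{alg}
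Let $e\in\q\setminus\g_0$ be a unit vector, and put $f=e^*$ and $m=[e,f]$. Suppose that $m\in\g_0$ and $[e,V]=0$. Then
\[
Q(U)=-B\big([m,U],(\ad f)^2U\big)+|[m,U]|^2-\ip{[m,U]}{e}^2
\]
is positive definite on a three-dimensional subspace of $V$.
\end{lemma}

\begin{proof}
Write $e=\sum e_j$ with $e_j\in\g_j$, and put $a=e_k$. Define symmetric operators $T,S$ on $V$ by
\[
TU=[m,U]=[e,[f,U]],\qquad \ip{SU}{U'}=B([f,U],[f,U']).
\]
Then $Q(U)=\ip{STU}{U}+|TU|^2-\ip{TU}{a}^2$. With $Y=[f,U]$ we have
\begin{equation}\label{ST}
\ip{TU}{U}=|Y_\p|^2+|Y_\kk|^2,\qquad \ip{SU}{U}=|Y_\p|^2-|Y_\kk|^2 .
\end{equation}

We claim that $S$ and $T$ commute. Apply $(\ad f)^3$ to the relation $[U,U']=0$ and pair with $e$ under $B$. The two outer terms of the Leibniz expansion vanish because $e$ commutes with $U$ and $U'$. The two inner terms give
\[
B(TU,(\ad f)^2U')=B(TU',(\ad f)^2U).
\]
So $ST$ is symmetric, which proves the claim.

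For reasons of degree, $\ip{SU}{U'}=-B(U,(\ad a^*)^2U')$, so $S$ depends only on $a$. The preceding arguments, applied to $a$ in place of $e$, show that $T_a=\ad[a,a^*]|_V$ is nonnegative and commutes with $S$. Furthermore
\[
Sa=-\big((\ad a^*)^2a\big)^*=[[a,a^*],a]=T_aa .
\]
Hence $a$ lies in $V_+$, the sum of the eigenspaces of $S$ with nonnegative eigenvalues. Let $V_-$ be the sum of the other eigenspaces. Both are $T$-invariant, so they are $Q$-orthogonal.

Let $V'$ be the orthogonal complement of $\ker(S+T)$. By \eqref{ST}, both $T$ and $S+T$ are positive definite on $V'$. On $V'\cap V_-$ we have $Q(U)=\ip{T(S+T)U}{U}$, which is positive definite. On $V'\cap V_+$ both $\ip{STU}{U}$ and $|TU|^2-\ip{TU}{a}^2$ are nonnegative. If both vanished for some $U\neq0$, then $TU$ would be a nonzero multiple of $a$, and $Sa=0$. But $\ip{Sa}{a}=|[a,a^*]|^2$, which is positive for a nonzero nilpotent $a$. So $Q$ is positive definite on $V'$.

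Finally, $U\in\ker(S+T)$ means that $[f,U]\in\kk$. Now $[f,U]\in\q$ and $\kk\cap\q\subset\g_0$. Therefore $[e_j^*,U]=0$ for $0<j<k$, and $[a^*,U]\in\kk$. The last condition says that $U\perp[\p_0,a]$. Some $e_j$ with $j>0$ is nonzero, so (b) or (c) gives $\dim V'\ge3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{levi}]
The characteristic covectors are the nonzero real multiples of $i\partial\varphi|_{\Sigma_\rho}$, at the points where the holomorphic fields from $\h_\CC$ annihilate $\varphi$. Lift to $G_\CC$. By right $G$-invariance we may assume that the point is $g=\exp(iw)$.

\emph{Step 1: a formula.} For $U\in\h_\CC$ let $\bU$ be the right-invariant holomorphic field with value $U$ at the identity. Consider a section $L=\bU+\bar{\mathbf Y}$ of $\V$, where $\mathbf Y$ is a $(1,0)$ field and $L\varphi\equiv0$. Then
\begin{align*}
\partial\varphi([\bU,\mathbf Y])&=-\bU\bar\bU\varphi-\mathbf Y\bU\varphi,\\
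\partial\varphi([\bar{\mathbf Y},\mathbf Y])&=-\bar{\mathbf Y}\bar\bU\varphi-\partial\bar\partial\varphi(\mathbf Y,\bar{\mathbf Y}).
\end{align*}
So, up to a nonzero real factor, the Levi form is
\[
\Lambda=4\big(\bU\bar\bU\varphi+2\re\mathbf Y\bU\varphi+\partial\bar\partial\varphi(\mathbf Y,\bar{\mathbf Y})\big).
\]
It is positive definite on the subspace $U=0$, which has dimension $n-1\ge2$. We must find two negative directions.

Let $Z'$ be the left-invariant holomorphic field of $Z\in\g_\CC$. Right $G$-invariance of $\varphi$ says that $\overline{Z'}\varphi=-(\bar Z)'\varphi$. At $g$, define $\xi\in\g$ and a bilinear form $\mu$ by
\[
B(\xi,Z)=2iZ'\varphi,\qquad \mu(Z,Y)=-4Z'Y'\varphi .
\]
Then $\mu(Z,\bar Y)=4\partial\bar\partial\varphi(Z',\overline{Y'})$ is a Hermitian form within $O(|w|)$ of $\ip{Z}{Y}$, and
\[
\mu(Z,Y)-\mu(Y,Z)=2iB(\xi,[Z,Y]).
\]
At $g$ we have $\bU=Z'$ with $Z=\Ad(g^{-1})U$, and $\mathbf Y=Y'$ for some $Y$. Here $B(\xi,Z)=B(\xi,Y)=0$. Left- and right-invariant fields commute, so with $Y=\bar Z+X$ we get
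\begin{align*}
\Lambda&=\mu(Z,\bar Z)-2\re\mu(Z,Y)+\mu(Y,\bar Y)\\
&=-2iB(\xi,[Z,\bar Z])+4\re\big(iB([Z,\xi],X)\big)+\mu(X,\bar X).
\end{align*}
The minimum over $X$ subject to $B(\xi,X)=0$ is $-\LL(U)$, where $\LL$ is the Hermitian form
\[
\LL(U)=2iB(\xi,[Z,\bar Z])+4\big(1+O(|w|)\big)\operatorname{dist}\big([\xi,Z],\CC\xi\big)^2 .
\]
It suffices to show that $\LL$ has two positive eigenvalues on $\uu_\CC$.

To compute $\xi$, take $X\in\g$ and write $g\exp(itX)\in\exp(iw_t)G$. Then $\exp(2iw_t)=g\exp(2itX)g$, so $\dot w_0=\frac{\ad w}{\sin\ad w}X$. Since $B(\xi,X)=\ip{w}{\dot w_0}$, this gives $\xi=\frac{\ad w}{\sin\ad w}w^*$. Put
\[
\e=|w|,\qquad f=w/\e,\qquad e=f^*,\qquad m=[e,f],\qquad \zeta=\Ad(g)\xi .
\]
Then
\[
\re\zeta=\e e+O(\e^3),\qquad \operatorname{Im}\zeta=-\e^2m,
\]
and
\begin{equation}\label{Lform}
\LL(U)=2iB\big([\zeta,U],\exp(2i\ad w)\bar U\big)+\big(4+O(\e)\big)|[\zeta,U]|^2-4|\ip{[\zeta,U]}{e}|^2 .
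\end{equation}
At a characteristic point $B(\zeta,\uu)=0$, that is, $\zeta\in\q_\CC$. Since $m^*=m$, it follows that $m\in\g_0$. In particular
\begin{equation}\label{radial}
\ip{[e,U]}{e}=-B(U,m)=0\qquad(U\in\uu_\CC).
\end{equation}

\emph{Step 2: terms of order $\e^2$.} Suppose that the proposition fails along a sequence of characteristic points with $\e\to0$. Pass to a subsequence along which $(e,f,m)$ converges to $(e_\infty,f_\infty,m_\infty)$. Then $e_\infty\in\q$ and $m_\infty\in\g_0$. Since $B(\zeta,[U,\bar U])=0$, formulas \eqref{Lform} and \eqref{radial} give
\[
\frac{\LL(U)}{4\e^2}\longrightarrow|[e_\infty,U]|^2+B\big([[e_\infty,U],\bar U],f_\infty\big)\qquad(U\in\uu_\CC).
\]
The last term vanishes on $V_\CC$, because $V$ is an abelian ideal of $\q$. If $[e_\infty,V]\ne0$, then (a), applied to the $\g_0$-component of $e_\infty$, gives two positive eigenvalues. If $e_\infty\in\g_0$, the last term vanishes on all of $\uu_\CC$, and (a) applies again. Both cases contradict our assumption.

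\emph{Step 3: terms of order $\e^4$.} There remains the case in which $e_\infty$ satisfies the hypotheses of Lemma \ref{alg}. Let $U\in V$ be a \emph{real} unit vector. Then $[\zeta,U]\in V_\CC$ and $|[\zeta,U]|=o(\e)$.

Expand the exponential in \eqref{Lform}. Its first two terms contribute nothing, since $B(V,V)=0$ and $B(V,[w,V])=0$. Taking real parts, we find that the first term of \eqref{Lform} equals
\[
-4\e^4B\big([m,U],(\ad f)^2U\big)+o(\e^4).
\]
Using \eqref{radial}, we also have
\begin{align*}
|[\zeta,U]|^2&=|[\re\zeta,U]|^2+\e^4|[m,U]|^2,\\
|\ip{[\zeta,U]}{e}|^2&=\e^4\ip{[m,U]}{e}^2+O(\e^6).
\end{align*}
Hence $\LL(U)\ge4\e^4(Q(U)-o(1))$ uniformly in $U$, where $Q$ is the form attached to $e_\infty$. By Lemma \ref{alg}, $\LL$ is eventually positive definite on a subspace of real dimension three. But a Hermitian form with at most one positive eigenvalue is nonpositive on a subspace of real codimension two. This is the final contradiction.
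\end{proof}

\subsection{Subelliptic estimates}
The next lemma is the classical estimate under Kohn's condition $Y(1)$ \cite{FK}. We give the proof because we need uniformity in $c$, and $\V$ need not be involutive when $c\neq0$.

\begin{lemma}\label{sub}
Let $0<\rho_0\le\rho_*$ and $s\geq0$. Uniformly for $(c,\rho)$ near $(0,\rho_0)$, smooth cochains $v$ of degree $0$ and $\alpha$ of degree $1$ on $\Sigma_\rho$ satisfy
\begin{align*}
\|v\|_{s+1/2}&\le C_s\big(\|D_cv\|_s+\|v\|_s\big),\\
\|\alpha\|_{1/2}&\le C\big(\|D_c\alpha\|_0+\|D_c^*\alpha\|_0+\|\alpha\|_0\big).
\end{align*}
The second estimate also holds for $\db$ on $(0,1)$-forms.
\end{lemma}

\begin{proof}
The case $s>0$ follows from the case $s=0$ by commuting with an elliptic operator of order $s$. By a pseudodifferential partition of unity of order zero, we may work in a small conic neighborhood of a covector $\eta$. If $\eta$ is not characteristic at $(0,\rho_0)$, both systems are elliptic there.

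Otherwise, choose a local orthonormal frame $(L_j)$ of $\V$, smooth in the parameters, that diagonalizes the Levi form at $\eta$ for $(0,\rho_0)$. Let $\lambda_j$ be the eigenvalues. The first-order operators $C_{jl}=[L_l^*,L_j]$ have principal symbols $\lambda_j\delta_{jl}$ there. Put $C_+=\sum_{\lambda_j>0}C_{jj}$. Since $\|L_jv\|_0^2=\|L_j^*v\|_0^2+\ip{C_{jj}v}{v}$, we have
\[
\sum_j\|L_jv\|_0^2\ge\ip{C_+v}{v}.
\]
For the principal parts of $D_c\alpha$ and $D_c^*\alpha$, integration by parts gives
\begin{align*}
\sum_{j<l}\|L_j\alpha_l-L_l\alpha_j\|_0^2+\Big\|\sum_jL_j^*\alpha_j\Big\|_0^2
&=\sum_{j,l}\|L_j\alpha_l\|_0^2-\sum_{j,l}\ip{C_{jl}\alpha_l}{\alpha_j}\\
&\ge\sum_{j,l}\ip{(C_+\delta_{jl}-C_{jl})\alpha_l}{\alpha_j}.
\end{align*}
At least two of the $\lambda_j$ are positive. So the symbols of $C_+$ and of the matrix $(C_+\delta_{jl}-C_{jl})$ are positive definite at $\eta$. They remain so for nearby covectors and parameters, and G\aa rding's inequality gives both estimates.

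For $\db$ the Levi form is definite of rank $n-1\ge2$, and the same matrix is positive definite for either sign.
\end{proof}

The last term in each estimate can be dropped on cochains of mean zero, provided that the corresponding kernel at $(0,\rho_0)$ contains no nonzero cochain of mean zero. Indeed, by Rellich's theorem, normalized counterexamples with $(c,\rho)\to(0,\rho_0)$ would accumulate on such a cochain, and it would be smooth by Theorem \ref{kn}.

Let $\A_\rho$ be the space of holomorphic functions of mean zero on $\Omega_\rho$ that are smooth up to the boundary. By Theorem \ref{kr}, a $D_0$-closed $0$-cochain extends holomorphically. A $D_0$-closed $1$-cochain is cohomologous to one vanishing on $T^{0,1}\Sigma_\rho$. The coefficients of the latter are CR functions, so they extend too. Thus, in degrees $0$ and $1$, the mean zero part of the cohomology of $D_0$ is $H^\bullet(\h,\A_\rho\otimes W)$.

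This cohomology is finite-dimensional. For if $\alpha$ is closed, Theorem \ref{kn} lets us solve $D_0^*D_0v=D_0^*\alpha$, and then $\alpha-D_0v$ lies in the finite-dimensional space $\ker D_0\cap\ker D_0^*$.

The module $W$ has a $\uu$-invariant flag with trivial quotients. By ergodicity $H^0(\uu,\A_\rho)=0$, and hence $H^0(\uu,\A_\rho\otimes W)=0$. Therefore, uniformly near $(0,\rho_0)$,
\begin{equation}\label{est0}
\|v\|_{s+1/2}\le C_s\|D_cv\|_s\qquad\text{for $v$ of mean zero.}
\end{equation}

\subsection{Vanishing of obstructions}
We now show that the transfer function of an analytic cocycle is analytic, with no loss of width.

\begin{proposition}\label{vanish}
For $0<\rho\le\rho_*$ we have $H^1(\uu,\A_\rho)=0$, and consequently $H^1(\h,\A_\rho\otimes W)=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: smooth solutions.} Let $\omega:\uu\to\A_\rho$ be a cocycle. By (d) and Theorem \ref{ram} there is $P\in C^\infty(M)$ of mean zero with $U_1P=\omega(U_1)$. Since $U_1$ is central in $\uu$, it annihilates $\omega(U)-UP$ for every $U\in\uu$. By ergodicity $UP=\omega(U)$. Thus $H^1(\uu,\A_\rho)=\mathcal P/\A_\rho$, where
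\[
\mathcal P=\Big\{P\in C^\infty(M):\ \int_MP=0,\ \ UP\in\A_\rho\text{ for all }U\in\uu\Big\}.
\]

\emph{Step 2: analyticity.} The space $\mathcal P$ is $\q$-invariant, because $\uu$ is an ideal of $\q$, and $\mathcal P/\A_\rho$ is finite-dimensional. Let $\mathbf P$ be a column of elements of $\mathcal P$ that span this quotient. For $X\in\q$,
\begin{equation}\label{ode}
X\mathbf P=A_X\mathbf P+\mathbf v_X,
\end{equation}
where $A_X$ is a constant matrix, $\mathbf v_X$ has entries in $\A_\rho$, and both are linear in $X$.

Let $Y=Y_1\cdots Y_l$ be a product of unit vectors $Y_b\in\g_{-j_b}$ with $j_b>0$, and put $J=\sum j_b\ge l$. Then
\[
E(Y\mathbf P)=(A_E-J)Y\mathbf P+Y\mathbf v_E .
\]
At a point where $|Y\mathbf P|$ is maximal, $\re\ip{EY\mathbf P}{Y\mathbf P}=0$. So for $l\ge|A_E|+1$,
\[
\sup_M|Y\mathbf P|\le\sup_M|Y\mathbf v_E|\le C^{l+1}\,l!\,.
\]
Hence $\mathbf P$ is analytic along the orbits of $\exp\uu^*$. Integrating \eqref{ode} shows that $\mathbf P(\exp(X)\exp(X')x)$ is analytic in $(X,X')\in\q\times\uu^*$ near $0$. These are analytic coordinates at $x$, so every element of $\mathcal P$ is analytic.

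\emph{Step 3: continuation.} Let $P\in\mathcal P$ and $\omega(U)=UP$. Let $r_1\in(0,\rho]$ be the supremum of the radii $r\le\rho$ for which $P$ extends to $\Omega_r$. Apply \eqref{est0} on $\Sigma_r$, with $\h=\uu$ and trivial coefficients, as $r\uparrow r_1$. All tangential derivatives of $P$ stay bounded, and by the Cauchy--Riemann equations so do all derivatives. Thus $P\in\A_{r_1}$.

Suppose $r_1<\rho$, and let $z\in\Sigma_{r_1}$. Near $z$, the holomorphic foliation defined by $\uu_\CC$ has independent first integrals $z_1,\dots,z_l$, where $l=n-\dim\uu$ is also the corank of $\V$. By the leafwise Poincar\'e lemma, $\omega$ has a holomorphic primitive $P_0$ on a full neighborhood of $z$. Then $\V$ annihilates $P-P_0$ on $\Sigma_{r_1}$ near $z$. By Proposition \ref{levi} and Theorem \ref{bct}, this difference is a holomorphic function of $z_1,\dots,z_l$ there.

By boundary uniqueness, $P$ therefore continues across every point of $\Sigma_{r_1}$. By compactness it extends to a larger tube, which is a contradiction. So $\mathcal P=\A_\rho$.

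The flag in $W$ now gives $H^1(\uu,\A_\rho\otimes W)=0$. Since $H^0(\uu,\A_\rho\otimes W)=0$ and $\uu$ is an ideal of $\h$, the inflation--restriction sequence gives the last assertion.
\end{proof}

A cochain of mean zero in $\ker D_0\cap\ker D_0^*$ is therefore exact and orthogonal to the exact cochains, so it vanishes. By the remark after Lemma \ref{sub}, uniformly near $(0,\rho_0)$,
\begin{equation}\label{est1}
\|\alpha\|_{1/2}\le C\big(\|D_c\alpha\|_0+\|D_c^*\alpha\|_0\big)\qquad\text{for $\alpha$ of mean zero.}
\end{equation}
By Theorem \ref{kr}, the same reasoning gives this estimate for $\db$ on all $(0,1)$-forms.

\subsection{Approximate solutions}

\begin{proposition}\label{approx}
Every $\rho_0\in(0,\rho_*)$ has a neighborhood $I$ for which there are constants $C$ and $\kappa\geq1$ with the following property. Let $c$ be real and sufficiently small, let $r-\delta<r$ lie in $I$, and let $\omega$ be a real holomorphic $1$-cochain of mean zero on $\Omega_r$. Then there is a real holomorphic $v$ with
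\begin{align*}
|v|_{r-\delta}&\le C\delta^{-\kappa}|\omega|_r,\\
|\omega-d^0_cv|_{r-\delta}&\le C\delta^{-\kappa}\big(|d^1_c\omega|_r+|R(c)|\,|\omega|_r\big).
\end{align*}
\end{proposition}

\begin{proof}
We work on $\Sigma=\Sigma_{r-\delta/2}$ and write $D=D_c$. By Theorem \ref{kn} there is a smooth $v_1$ of mean zero with $D^*Dv_1=D^*\omega$. Put $\alpha=\omega-Dv_1$. Then $D^*\alpha=0$ and $D\alpha=d^1_c\omega-DDv_1$. By \eqref{est1}, \eqref{DD} and \eqref{est0},
\[
\|\alpha\|_{1/2}\le C\big(\|d^1_c\omega\|_0+|R(c)|\,\|v_1\|_1\big),\qquad
\|v_1\|_1\le C\big(\|\omega\|_{1/2}+\|\alpha\|_{1/2}\big).
\]
Since $R(0)=0$, for small $c$ we can absorb $\|\alpha\|_{1/2}$. Cauchy's estimate then gives
\[
\|\alpha\|_0\le C\big(|d^1_c\omega|_r+\delta^{-1}|R(c)|\,|\omega|_r\big).
\]
Also $\alpha\perp Dv_1$, so $\|\alpha\|_0+\|v_1\|_0\le C\|\omega\|_0$.

The form $\db v_1$ is the restriction of $-\alpha$ to $T^{0,1}\Sigma$. By the estimate for $\db$ and Theorem \ref{kn}, the Kohn Laplacian $\Box_b$ on $(0,1)$-forms is uniformly invertible. Hence $v_2=\db^*\Box_b^{-1}\db v_1$ is smooth, $\db v_2=\db v_1$, and $\|v_2\|_0\le C\|\alpha\|_0$. So $v=v_1-v_2$ extends holomorphically to $\Omega_{r-\delta/2}$. On $\Sigma$ it satisfies
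\[
\|v\|_0\le C\|\omega\|_0,\qquad \|\omega-d^0_cv\|_{-1}=\|\alpha+Dv_2\|_{-1}\le C\|\alpha\|_0 .
\]

It remains to note that $|\psi|_{r-\delta}\le C\delta^{-\kappa}\|\psi\|_{-1}$ for every $\psi$ that is holomorphic on $\Omega_{r-\delta/2}$ and smooth up to $\Sigma$. Indeed, $\psi$ is harmonic for the K\"ahler metric $i\partial\bar\partial\varphi$, and its normal derivative on $\Sigma$ is a tangential derivative. Apply Green's formula with the Green function of $\Omega_{2\rho_*}$, whose derivatives are bounded by negative powers of the distance to the pole.

Finally, the operators $d_c$ have real coefficients. So we may replace $v$ by the holomorphic extension of $\re(v|_M)$.
\end{proof}

\subsection{The iteration; proof of Theorems \ref{fol} and \ref{act}}

\begin{proof}[Proof of Theorems \ref{fol} and \ref{act}]
Choose an interval $[r_\infty,r_0]\subset(\rho',\rho)$ on which Proposition \ref{approx} holds. Put $\delta_j=2^{-j-3}(r_0-r_\infty)$ and $r_{j+1}=r_j-4\delta_j$, so that $r_j\downarrow r_\infty$. Let $\beta_0=\beta$.

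Suppose that $\beta_j$ is small, real and holomorphic on $\Omega_{r_j}$, and that $R(\beta_j)=0$. Write $\beta_j=c_j+\omega_j$, where $c_j$ is constant and $\omega_j$ has mean zero, and put $\eta_j=|\omega_j|_{r_j}$. By \eqref{quad1},
\[
|R(c_j)+d^1_{c_j}\omega_j|_{r_j-\delta_j}\le C\delta_j^{-1}\eta_j^2 .
\]
The first summand is constant and the second has mean zero, so each satisfies such a bound separately. Proposition \ref{approx} now gives a real $v_j$ with
\[
|v_j|_{r_j-2\delta_j}\le C\delta_j^{-\kappa}\eta_j,\qquad
|\omega_j-d^0_{c_j}v_j|_{r_j-2\delta_j}\le C\delta_j^{-\kappa-1}\eta_j^2 .
\]
Provided that $\delta_j^{-\kappa-1}\eta_j$ is small, the maps $F_{tv_j}$, $0\le t\le1$, send $\Omega_{r_{j+1}}$ into $\Omega_{r_j-3\delta_j}$. Put $\beta_{j+1}=F_{v_j}^*\beta_j$. Then $R(\beta_{j+1})=0$, and \eqref{quad2} with Cauchy's estimates gives
\[
|\beta_{j+1}-c_j|_{r_{j+1}}\le C\delta_j^{-2\kappa-2}\eta_j^2 .
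\]
So, for a constant $C_1>1$,
\[
\eta_{j+1}+|c_{j+1}-c_j|\le C_1^{j+1}\eta_j^2,\qquad\text{whence}\qquad C_1^{j+2}\eta_j\le(C_1^2\eta_0)^{2^j}.
\]
If $\e_0$ is small, all the smallness conditions are therefore maintained, and $c_j$ converges to a constant $c_\infty=O(|\beta|_\rho)$.

The $C^1$ distances from $F_{v_j}$ to the identity on $\Omega_{r_{j+1}}$ have sum $O(\eta_0)$. Hence $F_{v_0}\circ\dots\circ F_{v_j}$ converges on $\Omega_{r_\infty}$ to a holomorphic map $F$ that preserves $M$ and is $O(\eta_0)$-close to the identity in $C^1$. It restricts to an analytic diffeomorphism of $M$, and $F^*\beta=c_\infty$.

Finally, $R(c_\infty)=0$. In Theorem \ref{fol} this says that the graph of $c_\infty$ is a subalgebra. In Theorem \ref{act} it says that $U\mapsto U+c_\infty U$ is a homomorphism.
\end{proof}

\section{Proof of Theorem \ref{smooth}; the maximal unipotent case}

\subsection{Proof of Theorem \ref{smooth}}
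The plan is to approximate $N$ by compact groups that have a circle factor, and then to perturb that circle.

\begin{proof}
Since $G$ is split, $\n=\mathrm{Lie}(N)$ has a basis of root vectors $X_\alpha$ such that the vectors $X_\alpha-X_\alpha^*$ form a basis of $\kk$. For a regular dominant $A$, the subalgebras $\Ad(\exp tA)\kk$ therefore converge to $\n$ as $t\to\infty$. So it suffices to approximate the orbit foliation of an arbitrary maximal compact subgroup $K\cong\mathrm U(r)$ by foliations of the required kind.

As $\G$ is torsion-free, compact subgroups act freely on $M$. Thus $M_1=\mathrm{SU}(r)\backslash M$ is an analytic principal circle bundle over $M_2=K\backslash M$. Let $Z$ generate the circle action. A $K$-invariant analytic metric on $M$ gives an analytic connection on this bundle and a metric on $M_2$. Let $Y$ be the horizontal lift of the gradient of a nonconstant analytic function on $M_2$.

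For $s>0$, pull back to $M$ the orbits of $Z+sY$. This gives analytic foliations that converge in $C^\infty$ to the foliation by $K$-orbits as $s\to0$. The leaves over critical points are compact, and the others are not. No leaf is dense, because each projects to a gradient trajectory in $M_2$.

Now let $H'\subset G$ be a connected Lie subgroup. If its closure is noncompact, it has a dense orbit by ergodicity. If its closure is compact, that closure acts freely, so either all orbits of $H'$ are compact or none is. In neither case is its orbit foliation homeomorphic to one of those above.
\end{proof}

\subsection{Remarks on the maximal unipotent case}\label{maximal}
Theorem C$'$ follows from Theorem \ref{smooth}. For any grading, a conjugate of $\n$ lies between $\uu$ and $\q$. So Theorems A$'$ and B$'$ follow from Theorems \ref{fol} and \ref{act} and the next proposition.

\begin{proposition}\label{exist}
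Every real simple Lie algebra of real rank $r\ge3$ has an admissible grading. For $\mathfrak{sl}(p+q,\RR)$ with $p,q\ge2$, the grading in which $\uu$ is the $p\times q$ block is admissible.
\end{proposition}

\begin{proof}
Let $\fa\subset\p$ be a maximal abelian subspace, and write the restricted roots in the usual coordinates. Choose $E\in\fa$ so that the set $\Psi$ of roots of $V$ is as follows.
\[
\begin{array}{c|c|l|l}
\text{type}&k&\Psi&\text{roots of $\g_1$ if $k=2$}\\ \hline
A_r&1&\epsilon_i-\epsilon_j,\ \ i\le p<j&\\
B_r,\ D_r&1&\epsilon_1\pm\epsilon_j,\ \text{and $\epsilon_1$ for $B_r$}&\\
F_4,\ E_8&2&\epsilon_1\pm\epsilon_j,\ \text{and $\epsilon_1$ for $F_4$}&\frac12(\epsilon_1\pm\dots\pm\epsilon_r)\\
C_r&1&\epsilon_i+\epsilon_j,\ \ i\le j&\\
BC_r&2&\epsilon_i+\epsilon_j,\ \ i\le j&\epsilon_i\\
E_6,\ E_7&1&\text{$16$, respectively $27$, roots}&
\end{array}
\]
In the first row $2\le p\le r-1$, and in the last row $E$ is a minuscule coweight. Order the roots so that $E$ is dominant. Let $\lambda\in\Psi$ be the highest root and $W_0$ the Weyl group of $\g_0$. The following facts can be read from the table.
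\begin{enumerate}
\item[(i)] The orbit $W_0\lambda$ spans $\fa^*$, and each element of $\Psi$ lies in the span of the others.
\item[(ii)] For each root $\gamma$ of $\g_0$, either two elements $\alpha\in\Psi$ have $\ip{\alpha}{\gamma^\vee}<0$, or one has $\ip{\alpha}{\gamma^\vee}=-2$.
\item[(iii)] If $k=2$, each root of $\g_1$ has positive product with at least three elements of $\Psi$.
\item[(iv)] $\Psi$ contains two distinct roots whose sum and difference are not roots.
\end{enumerate}
For $E_6$ and $E_7$ we have $\Psi=W_0\lambda$, and the number of elements in (ii) is $4$ and $6$ respectively.

Condition (d) follows from (iv).

For (a) and (b), apply $\exp(t\ad A)$ to $X$ for a generic $A\in\fa$, rescale, and let $t\to\infty$. Rank does not increase in the limit, so to bound the rank of a nonzero operator $\ad X|_V$ or $\ad X^*|_V$ from below we may assume that $X$ is a weight vector. If $X$ is a root vector, then $X$ and $X^*$ generate a copy of $\mathfrak{sl}(2,\RR)$. Its representation theory gives rank at least $2$ from (ii) when $X\in\g_0$, and rank at least $3$ from (iii) when $k=2$ and $X\in\g_1$. This proves (b).

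Now let $X=X_1+X_2$ have weight zero, with $X_1\in\kk$ and $X_2\in\fa$. The operators $\ad X_1$ and $\ad X_2$ commute, and they are skew and symmetric respectively. So the rank of $\ad X$ on $V$ is at least the rank of either. The rank of $\ad X_1$ is even, and that of $\ad X_2$ is at least $2$ by (i) if $X_2\neq0$. Hence $\dim[X,V]\ne1$ for all $X\in\g_0$.

The same discussion shows that an element $X\in\g_0$ with $[X,V]=0$ lies in $\kk$. If it is nonzero, it acts nontrivially on $\uu$, because $\uu$ and $\uu^*$ generate $\g$. Being skew, it then has rank at least $2$ on $\uu$. This proves (a).

For (c), let $K_0$ be the connected group with Lie algebra $\kk\cap\g_0$. Since $\g$ is simple, $V$ is an irreducible $\g_0$-module. By the Iwasawa decomposition of $\g_0$, it is spanned by the $K_0$-translates of the root space of $\lambda$. So for each nonzero $X\in V$ and each $\alpha\in W_0\lambda$, some $K_0$-translate of $X$ has a nonzero $\alpha$-component. These components are analytic functions on the connected group $K_0$, so a single translate $X'$ has all of them nonzero. By (i),
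\[
\dim[\p_0,X]=\dim[\p_0,X']\ge\dim[\fa,X']=r\ge3 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} A.~Andreotti and H.~Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France \textbf{90} (1962), 193--259.

\bibitem{BCT} M.~S. Baouendi, C.~H. Chang and F.~Treves, \emph{Microlocal hypo-analyticity and extension of CR functions}, J. Differential Geom. \textbf{18} (1983), 331--391.

\bibitem{DK1} D.~Damjanovi\'c and A.~Katok, \emph{Local rigidity of partially hyperbolic actions I. KAM method and $\mathbb Z^k$ actions on the torus}, Ann. of Math. \textbf{172} (2010), 1805--1858.

\bibitem{DK2} D.~Damjanovi\'c and A.~Katok, \emph{Local rigidity of homogeneous parabolic actions: I. A model case}, J. Mod. Dyn. \textbf{5} (2011), 203--235.

\bibitem{FF} L.~Flaminio and G.~Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. \textbf{119} (2003), 465--526.

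\bibitem{FK} G.~B. Folland and J.~J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Studies, vol.~75, Princeton University Press, 1972.

\bibitem{GJ} Y.~Guedes Bonthonneau and M.~J\'ez\'equel, \emph{FBI transform in Gevrey classes and Anosov flows}, arXiv:2001.03610.

\bibitem{J} N.~Jacobson, \emph{Schur's theorems on commutative matrices}, Bull. Amer. Math. Soc. \textbf{50} (1944), 431--436.

\bibitem{KS1} A.~Katok and R.~J. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{79} (1994), 131--156.

\bibitem{KS2} A.~Katok and R.~J. Spatzier, \emph{Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. \textbf{216} (1997), 287--314.

\bibitem{KN} J.~J. Kohn and L.~Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.

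\bibitem{KR} J.~J. Kohn and H.~Rossi, \emph{On the extension of holomorphic functions from the boundary of a complex manifold}, Ann. of Math. \textbf{81} (1965), 451--472.

\bibitem{Ma} H.~Maruhashi, \emph{Parameter rigid actions of simply connected nilpotent Lie groups}, Ergodic Theory Dynam. Systems \textbf{33} (2013), 1864--1875.

\bibitem{Mi} D.~Mieczkowski, \emph{The first cohomology of parabolic actions for some higher-rank abelian groups and representation theory}, J. Mod. Dyn. \textbf{1} (2007), 61--92.

\bibitem{Mo} C.~C. Moore, \emph{Ergodicity of flows on homogeneous spaces}, Amer. J. Math. \textbf{88} (1966), 154--178.

\bibitem{R} F.~A. Ram\'irez, \emph{Cocycles over higher-rank abelian actions on quotients of semisimple Lie groups}, J. Mod. Dyn. \textbf{3} (2009), 335--357.

\bibitem{W} Z.~J. Wang, \emph{Local rigidity of weak or no hyperbolicity algebraic actions}, J. Amer. Math. Soc. \textbf{38} (2025), 1107--1191.

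\end{thebibliography}

\end{document}
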